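\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\par\noindent\textbf{#1.} }{\hfill\rule{0.5em}{0.5em}\par\medskip}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bU}{\overline{U}}
\newcommand{\bH}{\overline{H}}
\newcommand{\barf}{\overline{f}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}
\title{The massless electron limit of the collisionless\\ Vlasov--Poisson system in three dimensions}
\author{Claude}
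\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive the Vlasov--Poisson system with massless electrons on $\R^3$ from the two-species Vlasov--Poisson system without collisions. Weak solutions converge, at an optimal rate, if the electron profile is flat at the energies which the potential can trap. They also converge for Maxwellian electrons in a radial potential which repels them. For Maxwellian electrons in general the limit fails: the Boltzmann relation is correct through second order in the amplitude, and its error is of order exactly $5/2$.
\end{abstract}

\section{Introduction}
We consider ions and electrons governed by
\begin{equation}\label{two}
\begin{cases}
\partial_t f+v\cdot\nabla_x f-\nabla U\cdot\nabla_v f=0,\\
\eps\,\partial_t g+w\cdot\nabla_x g+\nabla U\cdot\nabla_w g=0,\\
-\Delta U=\rho-\rho_e,\qquad \rho=\int_{\R^3}f\,dv,\qquad \rho_e=\int_{\R^3}g\,dw,
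\end{cases}
\end{equation}
in a periodic box $\T_L=(\R/L\mathbb{Z})^3$, which we identify with $[-L/2,L/2)^3$. Here $f(t,x,v)\ge0$ is the ion distribution, $g(t,x,w)\ge0$ is the electron distribution, and $\eps=(m_e/m_i)^{1/2}$. Lengths are measured in Debye units and time on the scale of the ions. As $\eps\to0$ and $L\to\infty$, the electrons are expected to take the form $g=F(|w|^2/2-U)$, where $F$ is their profile far from the perturbation. The ions should then solve the system with massless electrons on $\R^3$,
\begin{equation}\label{limit}
\begin{cases}
\partial_t\barf+v\cdot\nabla_x\barf-\nabla\bU\cdot\nabla_v\barf=0,\\
-\Delta\bU+n(\bU)=\overline\rho=\int_{\R^3}\barf\,dv,\qquad n(U):=\int_{\R^3}F(|w|^2/2-U)\,dw.
\end{cases}
\end{equation}
A Maxwellian profile gives the Boltzmann relation $n(U)=e^U$. In units where $n'(0)=1$, \eqref{limit} is the system of \cite{HNX1,HNX2} with $A(U)=1+U-n(U)$.

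We work under the following assumptions, with $T>0$ and $p\ge4$ fixed.
\begin{itemize}
\item \textit{Assumption 1:} $F:\R\to[0,\infty)$ is nonincreasing and right-continuous, $n(0)=1$, and $\int|w|^2F(|w|^2/2)dw<\infty$. Either $F$ has a \emph{plateau}, meaning that $F=F_0$ on $(-\infty,h_0)$ for some $h_0>0$, or $F(h)=(2\pi)^{-3/2}e^{-h}$ is the \emph{Maxwellian}.
\item \textit{Assumption 2:} $(\barf,\bU)$ is a classical solution of \eqref{limit} on $[0,T]$, with $\barf\ge0$. There are $V\ge1$ and a probability density $\mu\in C_c^\infty(\R^3)$ such that $\barf$ and $\mu$ vanish for $|v|\ge V$, and
\begin{gather*}
\jb{x}^p\big(|\barf-\mu|+|\partial_t\barf|+|\nabla_x\barf|\big)+|\nabla_v\barf|\le M^*,\\
\sum_{j\le2,\,|\alpha|\le3}\jb{x}^{p+|\alpha|}|\partial_t^j\partial_x^\alpha\bU|\le K,
\end{gather*}
where all these derivatives are continuous. We put
\[
h_*:=\sup_{t,x}\big(-\bU-\tfrac12x\cdot\nabla\bU\big)\in[0,K].
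\]
\item \textit{Assumption 3:} One of the following holds.
\begin{itemize}
\item[(P)] $F$ has a plateau with $h_0>h_*$.
\item[(R)] $F$ is the Maxwellian, $\bU$ is radial, and $\partial_r\bU\ge c_0\,r\jb{r}^{-p-2}$ for some $c_0>0$.
\end{itemize}
\end{itemize}
By the virial identity, an electron of energy above $h_*$ is not trapped by $\bU(t)$. Thus (P) says that $F$ is constant at every energy which could be trapped. Examples are the flat-topped Maxwellians and the degenerate Fermi gas $F=F_0\mathbf 1_{h<h_0}$, which gives the Thomas--Fermi law $n(U)=(1+U/h_0)^{3/2}$. Condition (R) describes a deplet\-ion of ions, which repels the electrons.

The Cauchy problem for the massless model was studied in \cite{Bou,GPI}. Landau damping near Penrose-stable equilibria in $\R^d$, $d\ge3$, was proved in \cite{BMM,HKNR} for the linear law $n=1+U$, and in \cite{HNX1} for nonlinear laws. Huang, Nguyen and Xu reached the critical dimension $d=2$ in \cite{HNX2}, and the periodic case is treated in \cite{GI}. These theorems concern collisionless dynamics, and all of them take the massless model as given.

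The known kinetic derivations of the model use collisions to drive the electrons to a Maxwellian. Bouchut and Dolbeault \cite{BD} and Herda \cite{Her} used Fokker--Planck operators. Bardos, Golse, Nguyen and Sentis \cite{BGNS} obtained the Boltzmann relation from a collisional two-species system, under hypotheses on the family of solutions. Flynn and Guo \cite{FG} justified the limit for the Vlasov--Poisson--Landau system. For the two-fluid analogue, where a pressure law is imposed, see \cite{GGPS}.

Without collisions there is no $H$-theorem. The electron equation has infinitely many steady states, and it must be controlled over $1/\eps$ electron transit times. On physical grounds, Gurevich \cite{Gur} argued that a slowly deepening well fills with a flat distribution of electrons, so that the Boltzmann relation acquires a correction with a fractional power of $U$. To our knowledge, no rigorous derivation of \eqref{limit} from \eqref{two} was known. This paper gives one, and determines the accuracy of the Boltzmann relation when electrons are trapped.

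\medskip
We first fix notation. Let $\kappa$ be smooth with $\mathbf 1_{|x|\le1}\le\kappa\le\mathbf 1_{|x|\le2}$, and set $\kappa_R=\kappa(\cdot/R)$. For $\psi$ on $[0,T]\times\R^3$, we regard $\psi_L:=\kappa_{L/5}\psi$ as a function on $\T_L$, and we write
\[
\|\psi\|_*:=\sup_{t,x}\sum_{j\le1,\,|\alpha|\le1}\jb{x}^{p+|\alpha|}|\partial_t^j\partial_x^\alpha\psi|.
\]
For large $L$, we transplant the solution of \eqref{limit} to $\T_L$ by setting
\[
U^L=\bU_L,\qquad H=\tfrac12|w|^2-U^L,\qquad g^L=F(H),\qquad \rho^L=-\Delta U^L+n(U^L).
\]
Let $f^L$ be $\kappa_{L/5}\barf+(1-\kappa_{L/5})\mu$ multiplied by the function of $(t,x)$ which makes $\int f^Ldv=\rho^L$. This factor is $1$ outside the shell $L/5\le|x|\le2L/5$. In the shell it differs from $1$ by $O(L^{-p})$, and its first derivatives are $O(L^{-p})$. In particular $(f^L,U^L)=(\barf,\bU)$ for $|x|\le L/5$.

Put $Y=F_0$ for a plateau and $Y=F(-K-1)$ for the Maxwellian, and let $h(y)=\sup\{h:F(h)>y\}$ for $0<y<Y$. The distance between a solution of \eqref{two} and the limit is measured by
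\begin{equation}\label{defD}
D(t)=\|f-f^L\|_{L^2_{x,v}}^2+\frac12\|\nabla(U-U^L)\|_{L^2_x}^2+\iint s\,dxdw,\qquad s=\int_{g^L}^{g}\big(H-h(y)\big)dy\ge0.
\end{equation}
For the Maxwellian, $s=g\log(g/g^L)-g+g^L$. For the Fermi gas, $s=|H-h_0||g-g^L|$. The additive constant in $U$ is fixed by $\int(U-U^L)dx=0$.

A \emph{weak solution} of \eqref{two} is a bounded, nonnegative distributional solution which is weakly continuous in time, for which $f(t),g(t)$ are equimeasurable with $f(0),g(0)$, and for which
\[
\mathcal E(t):=\frac12\iint|v|^2f+\frac12\iint|w|^2g+\frac12\int|\nabla U|^2\le\mathcal E(0)<\infty\qquad\text{for all }t.
\]
Such solutions exist globally for bounded neutral data of finite energy, by the classical constructions of \cite{Ars,DL1} and the transport theory of \cite{DL2}. We always assume that $f(0)$ vanishes for $|v|\ge V$ and that $g(0)\le Y$. The data are called \emph{prepared} if $(f,g)(0)=(f^L,g^L)(0)$; then $D(0)=0$.

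\begin{theorem}\label{main}
Under Assumptions 1--3 there exist $C,\eps_0,L_0>0$ such that, for $\eps\le\eps_0$ and $L\ge L_0$, every weak solution of \eqref{two} satisfies
\begin{equation}\label{rate}
\sup_{0\le t\le T}D(t)\le C\big(D(0)+\eps+L^{-1}\big).
\end{equation}
The power of $\eps$ is optimal. If \textup{(P)} holds, $\bU(0)=0$ and $\partial_t\bU(0)\not\equiv0$, then $\sup_{t\le T}D(t)\ge\eps/C$ whenever $\eps\le\eps_0$ and $L\ge1/\eps$.
\end{theorem}

The second theorem treats Maxwellian electrons without Assumption 3. All limits in it are taken along an arbitrary sequence of weak solutions with $\eps\to0$ and $L\to\infty$.

\begin{theorem}\label{maxw}
Let $F$ be the Maxwellian, let Assumption 2 hold, and take prepared data. Put $m_0=\sup_x\bU(0,x)$ and
\[
\mathcal B(\psi)=\sup_{t\le T}\Big|\int_0^t\!\!\int_{\T_L}\psi_L\Big(\rho_e-1-U-\frac{U^2}2\Big)dxdt'\Big|.
\]
\textbf{(1)} If $\sup_{t,x}\bU>m_0$, then $(\rho_e,\nabla U)$ does not converge to $(e^{\bU},\nabla\bU)$ in the sense of distributions on $(0,T)\times\R^3$.\\
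\textbf{(2)} If $K\le a\le1$, then for every $\psi\in C^1$ with $\|\psi\|_*\le1$,
\[
\limsup\ \sup_{t\le T}D(t)\le Ca^{7/2},\qquad \limsup\ \mathcal B(\psi)\le Ca^{5/2},
\]
where $C$ depends only on $p,T,V,M^*,\mu$.\\
\textbf{(3)} Suppose also that $\int(\bU(t_1)-m_0)_+^{7/2}dx\ge c_1a^{7/2}$ for some $t_1\le T$. There is $c>0$, depending only on $c_1$ and the parameters in \textup{(2)}, such that for $a\le c$,
\[
\liminf\ \sup_{t\le T}D(t)\ge ca^{7/2},\qquad \liminf\ \mathcal B(a^{-1}\partial_t\bU)\ge ca^{5/2}.
\]
\end{theorem}

\begin{remark}
Theorem \ref{main} requires no smallness of the limit solution beyond Assumption 3, and no relation between $\eps$ and $L$. Besides the ion distribution and the field, $D$ controls $\rho_e-n(U^L)$ in $L^2+L^1$; see Lemma \ref{coer}. The lower bound reflects the Landau damping of ion waves by electrons, whose relative size $(m_e/m_i)^{1/2}$ is classical in linear theory \cite{FrG}.
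\end{remark}

\begin{remark}
The results hold on bounded time intervals and for ions with compactly supported velocities. In Theorem \ref{maxw} we measure the error of the Boltzmann relation, but we do not identify the true limit.
\end{remark}

Each of the cases above occurs.

\begin{corollary}\label{cor}
Let $\mu\in C_c^\infty(\R^3)$ be a radial probability density, and let $a>0$ be small.\\
\textbf{(1)} For any profile with a plateau, any $T$ and any $f_1\in C^\infty_c(\R^6)$, a nonnegative datum $\mu+af_1$ generates a solution to which \eqref{rate} applies.\\
\textbf{(2)} For the Maxwellian, the datum $(-\Delta U_0+e^{U_0})\mu(v)$ with $U_0=-a\jb{x}^{-p}$ generates a solution satisfying \textup{(R)} on an interval independent of $a$.\\
\textbf{(3)} Let $0\not\equiv\varphi\in C_c^\infty(\R^3)$. The datum $(1+a\varphi(x)v_1)\mu(v)$ gives an example for the lower bound in Theorem \ref{main} if $F$ has a plateau. For the Maxwellian it gives an example for Theorem \ref{maxw}\textup{(1)} and \textup{(3)}, with $Ca$ in place of $a$.
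\end{corollary}

The main tool is a corrector built from electron orbits in the frozen potential. For fixed $t$, let $(X_\tau,W_\tau)$ solve
\[
\dot X_\tau=W_\tau,\qquad \dot W_\tau=\nabla\bU(t,X_\tau),\qquad (X_0,W_0)=(x,w)\in\R^6.
\]
This flow has generator $\cT=w\cdot\nabla_x+\nabla\bU\cdot\nabla_w$, and it conserves $\bH=|w|^2/2-\bU$. Given $h_*<h_1<h_2$, choose a smooth $\theta:\R\to[0,1]$ equal to $0$ on $(-\infty,h_1]$ and to $1$ on $[h_2,\infty)$, with $|\theta'|\le2/(h_2-h_1)$. Set
\begin{equation}\label{defchi}
\chi_0=\theta(\bH)\int_{-\infty}^0\psi(t,X_\tau)\,d\tau,\qquad \Lambda=\frac{K+h_2}{\min\{h_1-h_*,h_2-h_1\}},\qquad r_0=\sqrt{2(h_1-h_*)}.
\end{equation}

\begin{proposition}\label{key}
Let $\|\psi\|_*\le1$. Then $\chi_0$ is $C^1$, vanishes for $|w|<r_0$, and solves $\cT\chi_0=\theta(\bH)\psi$. With $\omega=w/|w|$,
\begin{equation}\label{keyest}
|w|\big(|\chi_0|+|\partial_t\chi_0|+|\nabla_x\chi_0|\big)+\jb{x}^{-1}|w|^2|\nabla_w\chi_0|\le C(\Lambda,p)\,\jb{x\wedge\omega}^{1-p}.
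\end{equation}
\end{proposition}

\begin{remark}
The gradient $\nabla_w\chi_0$ grows like $|x|$, but it is concentrated on a solid angle $|x|^{-2}$. It is therefore bounded in $L^\infty_xL^2_w$, with no room to spare. For this reason the proof does not extend to dimensions one and two.
\end{remark}

The argument combines Brenier's modulated energy \cite{Bre} (see also \cite{HK}), an energy--Casimir functional in the spirit of \cite{MP}, and a perturbed test function \cite{Ev}. The derivative of the modulated energy contains one term which is linear in the error. For untrapped electrons the corrector turns it into a quadratic term, up to small remainders. On the plateau the constraint $g\le F_0$ makes $s$ control $|g-g^L|$ linearly, so no information on the trapped orbits is needed.

Section 2 states the energy and closure estimates and deduces both theorems from them. Section 3 contains the pointwise estimates of the electron characteristics, and Section 4 the contribution of the electrons. In Section 5 we prove the energy estimate and construct the examples.

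\section{Dynamics of the modulated energy and Gronwall argument}
Write $\delta f=f-f^L$, $\delta g=g-g^L$, $\delta U=U-U^L$, and
\[
\eta=\eps+L^{-1},\qquad D_*(t)=\sup_{[0,t]}D.
\]
Implicit constants never depend on $\eps$, $L$ or the weak solution. Since $\delta U$ has mean zero, $\|\delta U\|_{L^6}\lesssim D^{1/2}$ uniformly in $L$. For $\phi=\phi(x,w)$ define
\begin{gather*}
\cA\phi(x)=-\int\phi\,F'(H)\,dw:=\int_0^Y r_y\int_{S^2}\phi(x,r_y\omega)\,d\omega dy,\qquad r_y=\big(2h(y)+2U^L\big)_+^{1/2},\\
\cL(\phi)=\iint\phi\,\delta g\,dxdw-\int\delta U\,\cA\phi\,dx.
\end{gather*}
The second expression for $\cA\phi$ makes sense also when $F$ has jumps. We have $\cA1=n'(U^L)$. Hence, if $\phi$ depends only on $x$,
\begin{equation}\label{defect}
\cL(\phi)=\int\phi\,\big(\rho_e-n(U^L)-n'(U^L)\,\delta U\big)dx,
\end{equation}
which is the defect in the linearized closure relation.

\begin{lemma}\label{coer}
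Let $\sigma(x,\omega)=\int_0^\infty s(x,r\omega)r^2dr$. For every $r_0>0$,
\begin{equation}\label{bath}
\int_0^\infty|\delta g|\,r^2dr\lesssim\sigma^{1/2}+\sigma,\qquad \int_{r_0}^\infty|\delta g|\,dr\lesssim r_0^{-3/2}\sigma^{1/2}.
\end{equation}
If $|\phi(x,r\omega)|\le\Phi(x,\omega)$ for all $r$, then
\begin{equation}\label{lin}
\iint|\phi\,\delta g|+|\cL(\phi)|\lesssim\big(\|\Phi\|_{L^2_{x,\omega}}+\|\Phi\|_{L^{6/5}_xL^1_\omega}\big)D^{1/2}+\|\Phi\|_{L^\infty}D.
\end{equation}
For a plateau, $s\ge(h_0-H)_+|\delta g|$. For the Maxwellian, $2Ys\ge|\delta g|^2$.
\end{lemma}
\begin{proof}
Both $g$ and $g^L$ lie in $[0,Y]$. With $e_y=|\mathbf 1_{y<g}-\mathbf 1_{y<g^L}|$ we have
\[
|\delta g|=\int_0^Ye_y\,dy,\qquad s=\int_0^Y|H-h(y)|\,e_y\,dy.
\]
Thus $|\delta g|\le\int_0^Y\mathbf 1_{|H-h(y)|\le\gamma}\,dy+s/\gamma$ for every $\gamma>0$. For $\gamma\le1$, the set $\{r:|H-h(y)|\le\gamma\}$ has $r^2dr$-measure $O(\gamma\jb{h(y)}^{1/2})$. For any $\gamma$, its intersection with $[r_0,\infty)$ has length at most $2\gamma/r_0$. Assumption 1 gives $\int_0^Y\jb{h(y)}^{5/2}dy<\infty$. The two integrals in \eqref{bath} are therefore $O(\gamma+\sigma/\gamma)$ and $O(\gamma/r_0+\sigma/(\gamma r_0^2))$ respectively, and we optimize in $\gamma$.

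Estimate \eqref{lin} follows from \eqref{bath}, from $\iint\sigma\,dxd\omega\le D$, and from $|\cA\phi|\lesssim\int\Phi\,d\omega$. For a plateau, $h(y)\ge h_0$. For the Maxwellian, the second derivative of $g\log g$ is at least $1/Y$ on $(0,Y]$. This gives the last two claims.
\end{proof}

The next proposition is proved in Section 5.

\begin{proposition}\label{energy}
Let Assumptions 1 and 2 hold, with $h_0>h_*$ in the case of a plateau. For large $L$ there is a bounded function $\fD\ge D$ on $[0,T]$ such that
\begin{equation}\label{en}
\fD(t)\le D(0)+CL^{-3}+C\int_0^t\fD\,dt'-\int_0^t\cL(\partial_tU^L)\,dt'.
\end{equation}
For the Maxwellian and $K\le1$, the constant $C$ depends only on $p,T,V,M^*,\mu$.
\end{proposition}

The following closure estimates are proved in Section 4.

\begin{proposition}\label{closure}
Under the same hypotheses, let $\|\psi\|_*\le1$, let $\theta,\Lambda,r_0$ be as in \eqref{defchi}, and let $\eta$ be small. Put $\mathcal R(t)=\eta+(\eta D_*(t))^{1/2}+\eta D_*(t)$.\\
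\textbf{(1)} With $C_1$ depending only on $\Lambda,p,Y$,
\[
\Big|\int_0^t\cL\big(\theta(H)\psi_L\big)dt'\Big|\le C_1r_0^{-3/2}\int_0^tD\,dt'+C\mathcal R(t).
\]
\textbf{(2)} If \textup{(R)} holds, then
\[
\Big|\int_0^t\cL\big((1-\theta(H))\psi_L\big)dt'\Big|\le C\int_0^tD\,dt'+C\mathcal R(t).
\]
\textbf{(3)} If \textup{(P)} holds, $\bU(0)=0$ and $\partial_t\bU(0)\not\equiv0$, then $\eps\lesssim D_*(T)+(\eta D_*(T))^{1/2}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\psi=\partial_t\bU/K$, so that $\|\psi\|_*\le1$. In case (P) choose $h_*<h_1<h_2<h_0$. Then $\cA((1-\theta(H))\psi_L)=0$, and Lemma \ref{coer} gives
\[
\big|\cL\big((1-\theta(H))\psi_L\big)\big|\le(h_0-h_2)^{-1}D.
\]
In case (R) choose any $h_1,h_2$ and use Proposition \ref{closure}(2) for this term. In both cases, \eqref{en} and Proposition \ref{closure}(1) show that $\fD_*(t)=\sup_{[0,t]}\fD$ satisfies
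\[
\fD_*(t)\le D(0)+C\int_0^t\fD_*\,dt'+C\big(\eta+(\eta\fD_*(t))^{1/2}+\eta\fD_*(t)\big).
\]
For small $\eta$ the last two terms are bounded by $\frac12\fD_*(t)+C\eta$. Gronwall's lemma gives \eqref{rate}. If $L\ge1/\eps$, then $\eta\le2\eps$, and the lower bound follows from Proposition \ref{closure}(3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{maxw}]
\textbf{Step 1)} We begin with a lower bound. Since $m_0\ge0$, we have $g(t)\le\sup g(0)\le F(-m_0)$. For $|x|\le L/5$ it follows that
\[
|\delta g|\ge(2\pi)^{-3/2}\big(e^{\bU-|w|^2/2}-e^{m_0}\big)_+\ge(2\pi)^{-3/2}\big(\bU-m_0-\tfrac12|w|^2\big)_+.
\]
We square this and integrate, using Lemma \ref{coer}. We also apply Gronwall's lemma to \eqref{en}. For every $t_1\le T$ this yields
\begin{equation}\label{sandwich}
\int_{|x|\le L/5}(\bU(t_1)-m_0)_+^{7/2}dx\lesssim D_*(T)\lesssim L^{-3}+\sup_{t\le T}\Big|\int_0^t\cL(\partial_tU^L)dt'\Big|.
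\end{equation}

\textbf{Step 2)} We prove (1). By \eqref{lin}, $|\cL(\partial_tU^L)|\lesssim D^{1/2}+D$, so \eqref{en} gives $D_*(T)\lesssim1$. Thus $\delta U$ is bounded in $L^\infty_tL^6_x$, and $\rho_e-e^{U^L}$ is bounded in $L^\infty_t(L^2_x+L^1_x)$.

Suppose that $(\rho_e,\nabla U)\to(e^{\bU},\nabla\bU)$ in distributions. A weak limit of $\delta U$ belongs to $L^\infty_tL^6(\R^3)$ and has zero gradient, so $\delta U\to0$ in distributions. The functions $\mathbf 1_{[0,t]}\partial_t\bU$ and $\mathbf 1_{[0,t]}e^{\bU}\partial_t\bU$ are limits of test functions in $L^1_t(L^{6/5}_x\cap L^\infty_x)$. By \eqref{defect}, $\int_0^t\cL(\partial_tU^L)dt'\to0$ for each $t$. These integrals are uniformly Lipschitz in $t$, so the convergence is uniform. This contradicts \eqref{sandwich} at a time $t_1$ where $\sup_x\bU(t_1)>m_0$.

\textbf{Step 3)} We prove (2). We may take $K=a$. Choose $h_1=2a$ and $h_2=3a$. Since $h_*\le a$, we have $\Lambda\le4$ and $r_0\ge a^{1/2}$. The function $1-\theta(H)$ is supported in $|w|^2\le8a$, a ball of volume $O(a^{3/2})$. For $\|\psi\|_*\le1$, Lemma \ref{coer} therefore gives
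\[
\big|\cL\big((1-\theta(H))\psi_L\big)\big|\lesssim a^{3/4}\|\delta g\|_{L^2}+a^{3/2}\|\delta U\|_{L^6}\lesssim a^{3/4}D^{1/2}.
\]
Together with Proposition \ref{closure}(1),
\begin{equation}\label{small}
\Big|\int_0^t\cL(\psi_L)dt'\Big|\le C\int_0^t\big(a^{3/4}D^{1/2}+a^{-3/4}D\big)dt'+C_a\mathcal R(t),
\end{equation}
where $C$ is independent of $a$. Take $\psi=a^{-1}\partial_t\bU$ and insert \eqref{small} in \eqref{en}. Since $a^{7/4}D^{1/2}\le a^{7/2}+D$ and $a^{1/4}\le1$, Gronwall's lemma gives $D_*(T)\le Ca^{7/2}+C_a\eta$ for $\eta$ small in terms of $a$. This is the first bound.

Returning to \eqref{small} with a general $\psi$, we obtain
\[
\limsup\ \sup_{t\le T}\Big|\int_0^t\cL(\psi_L)dt'\Big|\lesssim a^{5/2}+a^{11/4}.
\]
Moreover
\[
\big|e^{U^L}(1+\delta U)-1-U-\tfrac12U^2\big|\lesssim a^3+a^2|\delta U|+|\delta U|^2.
\]
By \eqref{defect}, and since $\psi_L$ is bounded in $L^1\cap L^\infty$,
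\begin{equation}\label{poly}
\limsup\ \Big|\mathcal B(\psi)-\sup_{t\le T}\Big|\int_0^t\cL(\psi_L)dt'\Big|\Big|\lesssim a^3.
\end{equation}
This gives the second bound.

\textbf{Step 4)} Under the hypothesis of (3), the first inequality in \eqref{sandwich} gives $\liminf D_*(T)\gtrsim c_1a^{7/2}$. The second inequality and \eqref{poly} then give $\liminf\mathcal B(a^{-1}\partial_t\bU)\ge c'a^{5/2}-Ca^3$. This proves (3).
\end{proof}

\section{Pointwise estimates of characteristics}
All orbits which move at a definite speed will be reduced by scaling to the following lemma. The variable $t$ is a parameter.

\begin{lemma}\label{orbit}
Let $Z''=\nabla\Phi(t,Z)$ on a closed interval $I$, possibly unbounded. Suppose that along the orbit
\[
|Z'|\le B,\qquad(|Z|^2)''\ge B^{-1},\qquad|\nabla\Phi|+|\nabla\partial_t\Phi|+\jb{Z}|\nabla^2\Phi|\le B\jb{Z}^{-p-1}.
\]
Shift the variable $\tau\in I$ so that $b=\min_I|Z|$ is attained at $\tau=0$. Let $\gamma\in\R$, let $y$ solve
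\[
y''=\nabla^2\Phi(t,Z)\,y+\gamma\nabla\partial_t\Phi(t,Z),
\]
and put $m=|y(\tau_0)|+\jb{Z(\tau_0)}|y'(\tau_0)|+|\gamma|$ for some $\tau_0\in I$. Then, with constants depending only on $B$ and $p$,
\begin{gather}
\jb{b}+|\tau|\lesssim\jb{Z(\tau)},\qquad|Z\wedge Z'|\lesssim\jb{b},\qquad\jb{\tau}^{-1}|y(\tau)|+|y'(\tau)|\lesssim m,\label{o1}\\
\int_I\jb{Z}^{-p}d\tau\lesssim\jb{b}^{1-p},\qquad\int_I\jb{Z}^{-p-1}|y|\,d\tau\lesssim m\jb{b}^{1-p}.\label{o2}
\end{gather}
\end{lemma}
\begin{proof}
Convexity gives $|Z(\tau)|^2\ge b^2+\tau^2/(2B)$, also when $0$ is an endpoint of $I$. We have $|Z\wedge Z'|\le Bb$ at $\tau=0$, and $|(Z\wedge Z')'|\le B\jb{Z}^{-p}$ is integrable. This proves the first two bounds.

The matrix $\nabla^2\Phi(t,Z)$ is symmetric, and $\int_I\jb{\tau}|\nabla^2\Phi|d\tau\lesssim1$. By Gronwall's lemma, the fundamental matrix of the homogeneous equation, normalized at $\tau=0$, has the form
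\[
\begin{pmatrix}P_1&P_2\\P_1'&P_2'\end{pmatrix},\qquad|P_i|\lesssim\jb{\tau},\quad|P_i'|\lesssim1.
\]
It is symplectic, so its inverse has rows $(P_2'^{\,T},-P_2^T)$ and $(-P_1'^{\,T},P_1^T)$. Hence data $(y,y')$ at $\tau_0$ correspond to data at $0$ of size $O(|y|+\jb{\tau_0}|y'|)$. Since $\int_I\jb{\tau}|\nabla\partial_t\Phi|d\tau\lesssim1$, Duhamel's formula gives the last bound in \eqref{o1}. Finally \eqref{o2} follows from \eqref{o1}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
A positive maximum of $-\bU(t)$ is a critical point, so $-\bU\le h_*$. On an orbit with $\bH\ge h_1$,
\[
\bH-h_*\le\tfrac12|W_\tau|^2\le\bH+K,\qquad\frac{d^2}{d\tau^2}\frac{|X_\tau|^2}2=2\bH+2\bU+X_\tau\cdot\nabla\bU\ge2(\bH-h_*).
\]
Thus $|w|\ge r_0$. Also $\bH+K\le\Lambda(\bH-h_*)$, so that $|W_\tau|^2$, $\bH-h_*$ and $|w|^2$ are comparable and $K\lesssim|w|^2$. Lemma \ref{orbit} therefore applies to $Z(\tau)=X_{\tau/|w|}$, $\tau\le0$, with $\Phi=\bU/|w|^2$ and $B=B(\Lambda)$.

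The derivatives of the orbit in $x$, $w$ and $t$ solve the equation for $y$. The corresponding sizes are $m\lesssim1$, $m\lesssim\jb{x}/|w|$ and $m\lesssim1$. By \eqref{o1}, $\jb{x\wedge\omega}\lesssim\jb{b}$. Hence \eqref{o2} gives \eqref{keyest} for the integral in \eqref{defchi}. The bounds are locally uniform, which justifies differentiation under the integral sign.

On the support of $\theta'(\bH)$ we have $|w|^2\le2(h_2+K)$. So the cutoff satisfies $|\nabla_{t,x}\theta(\bH)|+|w||\nabla_w\theta(\bH)|\lesssim\Lambda$, and \eqref{keyest} holds for $\chi_0$. The identity $\cT\chi_0=\theta(\bH)\psi$ follows from the group property of the flow.
\end{proof}

Under (R) we also need a corrector for the remaining electrons. These may be arbitrarily slow, or may linger near the top of the potential barrier.

\begin{proposition}\label{slow}
Assume \textup{(R)} and $\|\psi\|_*\le1$. The function
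\[
\chi_1=(1-\theta(\bH))\int_{-\infty}^0\psi(t,X_\tau)\,d\tau
\]
belongs to $H^1_{\rm loc}([0,T]\times\R^6)$ and solves $\cT\chi_1=(1-\theta(\bH))\psi$. For all $t$ and $x$,
\begin{equation}\label{slowest}
\|\chi_1\|_{L^1_w}+\|\chi_1\|_{L^2_w}^2+\|\partial_t\chi_1\|_{L^2_w}^2\lesssim\jb{x}^{-2},\qquad\|\nabla_w\chi_1\|_{L^2_w}\lesssim1.
\end{equation}
\end{proposition}
\begin{proof}
Write $Q(r)=-\bU(t,x)$ with $r=|x|$. By (R), $Q$ is decreasing and $Q\sim\jb{r}^{-p}$. Consider a backward orbit of energy $\bH=u^2\le h_2$, and put $\ell=u^{-2/p}\gtrsim1$.

\textbf{Step 1)} \emph{Outside the unit ball.} We have
\[
\frac{d^2}{d\tau^2}\frac{|X_\tau|^2}{2}=|W_\tau|^2+r|Q'(r)|\ge0,
\]
and the right side is $\gtrsim u^2$ when $r\ge1$. So the backward orbit visits the open unit ball during at most one interval. Let $\tau_*\ge0$ be its length.

Along the orbit $Q\le u^2$, so $\jb{X_\tau}\gtrsim\ell\jb{X_\tau/\ell}$. On each of the remaining intervals, of which there are at most two, Lemma \ref{orbit} therefore applies with a uniform $B$ to
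\[
Z(\tau)=\ell^{-1}X_{\ell\tau/u},\qquad\Phi=u^{-2}\bU(t,\ell\,\cdot).
\]
In the same way, $\tilde\psi=u^{-2}\psi(t,\ell\,\cdot)$ satisfies $|\tilde\psi|+|\partial_t\tilde\psi|+\jb{Z}|\nabla\tilde\psi|\lesssim\jb{Z}^{-p}$ along the orbit.

\textbf{Step 2)} \emph{Inside the unit ball.} If the orbit enters the ball, then $u\sim\ell\sim1$ and $|x\wedge w|\lesssim1$. In the ball,
\[
\nabla^2\bU=\lambda^2I+O(|x|),\qquad\lambda=(-Q''(0))^{1/2}\sim1.
\]
The function $r=|X_\tau|$ satisfies $r''\ge|Q'(r)|\gtrsim r$ in distributions, and $|r'|\lesssim1$. Hence $\int|X_\tau|d\tau\lesssim1$ over the visit. Compare the variational equation with $y''=\lambda^2y$ and apply Gronwall's lemma. After a time $\tau$ in the ball, $|y|+|y'|+|\gamma|$ has grown by a factor $O(e^{\lambda\tau})$. Put $J=e^{\lambda\tau_*}\ge1$.

To estimate $J$, let $S$ be the radial function with $S'(r)=(2Q(0)-2Q(r))^{1/2}$. It is $C^2$, and $\nabla^2S=\lambda I+O(|x|)$ in the ball. Differentiating $\frac12|\nabla S|^2+Q=Q(0)$, we find that $z=W_\tau-\nabla S(X_\tau)$ solves
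\[
\dot z=-\nabla^2S(X_\tau)\,z.
\]
During the backward visit, $|z|$ therefore grows by a factor comparable to $J$, while $|z|\lesssim1$. If $(x_1,w_1)$ is the point where this visit starts, we obtain
\begin{equation}\label{J}
J\lesssim|w_1-\nabla S(x_1)|^{-1}.
\end{equation}
For $|x|<1$ we have $(x_1,w_1)=(x,w)$.

For $|x|\ge1$, split $w$ into its radial component $w_r$ and the orthogonal part $w_\perp$. Convexity gives $w_r\ge0$. Conservation of energy and of angular momentum gives
\[
|\bH-Q(0)|+|x||w_\perp|\lesssim|w_1-\nabla S(x_1)|.
\]
Now $2(\bH-Q(0))=w_r^2-S'(|x|)^2+|w_\perp|^2$ and $S'(|x|)\gtrsim1$. So \eqref{J} implies
\[
J\lesssim\big(|w_r-S'(|x|)|+|x||w_\perp|\big)^{-1}.
\]
In both cases $J\lesssim|w-\nabla S(x)|^{-1}$. Since $|\xi|^{-2}$ is locally integrable on $\R^3$, rescaling $w_\perp$ by $\jb{x}$ gives
\begin{equation}\label{J2}
\int_{\{w:\ \bH\le h_2,\ \tau_*>0\}}J^2\,dw\lesssim\jb{x}^{-2}.
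\end{equation}

\textbf{Step 3)} \emph{Integration in $w$.} Apply \eqref{o1} and \eqref{o2} before and after the visit, and Step 2 during it, noting that $\tau_*\lesssim J$. Undoing the scaling, we obtain for $w\ne\nabla S(x)$
\begin{equation}\label{pt}
\frac{|\chi_1|+|\partial_t\chi_1|+|\nabla_x\chi_1|}{\ell u}+\frac{|\nabla_w\chi_1|}{\ell+|x|}\lesssim J\Big\langle\frac{x\wedge w}{\ell u}\Big\rangle^{1-p}.
\end{equation}
Derivatives falling on $\theta(\bH)$ are harmless, as they occur only where $u\sim1$. By \eqref{J2}, the velocities with $\tau_*>0$ satisfy \eqref{slowest}.

For the other velocities $J=1$, and we decompose dyadically in $u\lesssim1$. For $q>2$,
\[
\int_{|w|\lesssim u}\Big\langle\frac{x\wedge w}{\ell u}\Big\rangle^{-q}dw\lesssim\frac{u^3\ell^2}{(\ell+|x|)^2}.
\]
A dyadic piece thus contributes $O(u^{4-6/p}\jb{x}^{-2})$ to $\|\chi_1\|_{L^1_w}$. It contributes $O(u^{5-8/p}\jb{x}^{-2})$ to $\|\chi_1\|^2_{L^2_w}+\|\partial_t\chi_1\|^2_{L^2_w}$, and $O(u^{3-4/p})$ to $\|\nabla_w\chi_1\|^2_{L^2_w}$. All the exponents are positive, and \eqref{slowest} follows.

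Finally, $\chi_1$ is $C^1$ and solves the equation away from the $C^1$ submanifold $\{w=\nabla S\}$, which has codimension three. By \eqref{pt}, $\chi_1$ and its gradient are locally square integrable. Almost every line parallel to a coordinate axis misses this submanifold, so $\chi_1\in H^1_{\rm loc}$.
\end{proof}

\section{Contribution of the electrons}
In this section $R=\min\{1/\eps,L/10\}\sim\eta^{-1}$. On the support of $\kappa_R$ we have $U^L=\bU$, $H=\bH$ and $\psi_L=\psi$.

\begin{lemma}\label{ident}
Let $\chi=\kappa_R\chi_0$, or let $\chi=\kappa_R\chi_1$ in case \textup{(R)}. Then
\begin{equation}\label{id}
\begin{aligned}
\int_0^t\cL(\cT\chi)\,dt'={}&\eps\Big[\iint\chi\,\delta g\Big]_0^t-\eps\int_0^t\!\!\iint\partial_t\chi\,\delta g\\
&+\eps\int_0^t\!\!\int\partial_t\bU\,\cA\chi-\int_0^t\!\!\iint\nabla\delta U\cdot\nabla_w\chi\,\delta g.
\end{aligned}
\end{equation}
The same identity holds with $\chi_0(t,x,-w)$ in place of $\chi_0$.
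\end{lemma}
\begin{proof}
The weak form of the electron equation is
\[
\eps\Big[\iint\chi g\Big]_0^t=\int_0^t\!\!\iint\big(\eps\partial_t\chi+\cT\chi+\nabla\delta U\cdot\nabla_w\chi\big)g.
\]
The function $\kappa_R\chi_0$ is an admissible test function. Indeed, a cutoff at large $|w|$ can be removed by \eqref{keyest}, because $\int\jb{w}^{-1}g\,dw\in L^\infty_tL^{5/2}_x$ for bounded $g$ of finite energy. The function $\kappa_R\chi_1$ is admissible by density, since it is in $H^1$ and has compact support.

On the other hand, $\cT$ is divergence free and annihilates functions of $H$. Therefore
\begin{gather*}
\iint\cT\chi\,g^L=0,\qquad\frac{d}{dt}\iint\chi g^L=\iint\partial_t\chi\,g^L+\int\partial_t\bU\,\cA\chi,\\
\iint\nabla\delta U\cdot\nabla_w\chi\,g^L=-\iint\chi F'(H)\,\cT\delta U=-\int\delta U\,\cA(\cT\chi).
\end{gather*}
For smooth $F$ these are integrations by parts. For a general plateau profile, they follow by applying the divergence theorem to the sets $\{H<h(y)\}$ and integrating in $y$. Subtraction gives \eqref{id}.
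\end{proof}

\begin{proof}[Proof of Proposition \ref{closure}]
We use repeatedly that
\begin{equation}\label{angle}
\int_{S^2}\jb{x\wedge\omega}^{-q}d\omega\lesssim\jb{x}^{-2}\qquad(q>2).
\end{equation}

\textbf{Step 1)} We prove (1). With $\chi=\kappa_R\chi_0$,
\begin{equation}\label{split}
\theta(H)\psi_L=\cT\chi+(1-\kappa_R)\theta(H)\psi_L-\chi_0\,w\cdot\nabla\kappa_R.
\end{equation}
By \eqref{keyest}, the last two terms are bounded by a multiple of
\[
\Phi=\jb{x}^{-p}\mathbf 1_{|x|\ge R}+R^{-1}\jb{x\wedge\omega}^{1-p}\mathbf 1_{R\le|x|\le2R}.
\]
By \eqref{angle}, $\|\Phi\|_{L^2}+\|\Phi\|_{L^{6/5}_xL^1_\omega}\lesssim R^{-1/2}$, and $\|\Phi\|_{L^\infty}\lesssim R^{-1}$. By \eqref{lin}, these two terms contribute $O((\eta D)^{1/2}+\eta D)$ to $\cL$.

We turn to $\cL(\cT\chi)$, which is given by \eqref{id}. We have $|\chi|+|\partial_t\chi|\lesssim r_0^{-1}\jb{x\wedge\omega}^{1-p}\mathbf 1_{|x|\le2R}$. By \eqref{lin} and \eqref{angle}, the first two terms on the right of \eqref{id} are
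\[
O\big(\eps R^{1/2}D_*^{1/2}+\eps D_*\big)=O\big((\eta D_*)^{1/2}+\eta D_*\big).
\]
The third term is $O(\eps)$. For the last one, \eqref{keyest}, \eqref{bath} and \eqref{angle} give, at each $x$,
\[
\int|\nabla_w\chi||\delta g|\,dw\lesssim\int_{S^2}\jb{x}\jb{x\wedge\omega}^{1-p}\int_{r_0}^\infty|\delta g|\,dr\,d\omega\lesssim r_0^{-3/2}\Big(\int_{S^2}\sigma\,d\omega\Big)^{1/2}.
\]
The constants here depend only on $\Lambda,p,Y$. By the Cauchy--Schwarz inequality in $x$,
\[
\Big|\iint\nabla\delta U\cdot\nabla_w\chi\,\delta g\Big|\le C_1r_0^{-3/2}D.
\]
This proves (1).

\textbf{Step 2)} We prove (2). Use \eqref{split} with $1-\theta$ and $\chi_1$ in place of $\theta$ and $\chi_0$. The velocities are now bounded, $\|\delta g\|_{L^2}\lesssim D^{1/2}$, and $|\cA\phi|\lesssim\|\phi\|_{L^1_w}$. Hence
\[
|\cL(\phi)|\lesssim\big(\|\phi\|_{L^2}+\|\phi\|_{L^{6/5}_xL^1_w}\big)D^{1/2}.
\]
By \eqref{slowest}, the last two terms in \eqref{split} contribute $O(R^{-1/2}D^{1/2})$. Also $\|\chi\|_{L^2}+\|\partial_t\chi\|_{L^2}\lesssim R^{1/2}$, so the first three terms on the right of \eqref{id} are $O(\eps R^{1/2}D_*^{1/2}+\eps)$. The integrand in time of the last term is at most
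\[
\|\nabla\delta U\|_{L^2}\|\nabla_w\chi\|_{L^\infty_xL^2_w}\|\delta g\|_{L^2}\lesssim D.
\]
This proves (2).

\textbf{Step 3)} We prove (3). Choose $h_2<h_0$ and $\psi=\partial_t\bU/K$. By time reversal,
\[
\chi^\sharp(t,x,w):=\chi_0(t,x,w)+\chi_0(t,x,-w)=\theta(\bH)\int_{-\infty}^{\infty}\psi(t,X_\tau)\,d\tau.
\]
This function satisfies \eqref{keyest} and $\cT\chi^\sharp=0$. Apply \eqref{id} to $\kappa_R\chi^\sharp$, and estimate all terms except the third one on the right as in Step 1. We find
\[
\eps\Big|\int_0^t\!\!\int\kappa_R\,\psi\,\cA\chi^\sharp\Big|\lesssim D_*(T)+(\eta D_*(T))^{1/2}.
\]
As $\eta\to0$, the integral tends to $\int_0^t\Gamma$. Here $\Gamma(t)=\int_{\R^3}\psi\,\cA\chi^\sharp dx$, with $\cA$ formed from $\bU$, is continuous in $t$. At $t=0$ the orbits are straight lines, and $\theta(h(y))=1$. Therefore
\[
\Gamma(0)=Y\int_{S^2}\int_{\omega^\perp}\Big(\int_\R\psi(0,\xi+\tau\omega)\,d\tau\Big)^2d\xi\,d\omega.
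\]
This is positive, because the X-ray transform is injective and $\psi(0)\not\equiv0$. Fixing a small $t>0$ proves (3).
\end{proof}

\section{Proof of Proposition \ref{energy} and Corollary \ref{cor}}
\begin{proof}[Proof of Proposition \ref{energy}]
Derivatives in time below are understood in integrated form. The residual
\[
q=(\partial_t+v\cdot\nabla_x-\nabla U^L\cdot\nabla_v)f^L
\]
is supported in $\{L/5\le|x|\le2L/5,\ |v|\le V\}$ and is $O(L^{-p})$. Hence
\begin{equation}\label{res}
\|q\|_{L^2}+\|q\|_{L^{6/5}_xL^1_v}\lesssim L^{-3/2}.
\end{equation}

\textbf{Step 1)} \emph{The ion distribution.} The norm $\|f\|_{L^2}$ is conserved. Using $f^L$ as a test function, we obtain
\begin{equation}\label{L2}
\frac{d}{dt}\|\delta f\|_{L^2}^2=2\iint\delta f\,\big(\nabla\delta U\cdot\nabla_vf^L-q\big)\lesssim D+L^{-3}.
\end{equation}

\textbf{Step 2)} \emph{Fast ions.} The velocity support of $f$ is not controlled, so we retain a part of the kinetic energy. Let $M\ge\|\nabla U^L\|_{L^\infty}$ be independent of $L$. Let $\vartheta$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put
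\[
\Psi(t,v)=\int_0^{|v|}r\,\vartheta(r-V-Mt)\,dr,\qquad\Pi(t,v)=\tfrac12|v|^2-\Psi(t,v).
\]
Then $\Psi\ge0$, and $\Psi=0$ for $|v|\le V$. The function $\Pi$ is bounded, and $\nabla\Pi$ vanishes for $|v|\ge V+MT+1$. An integration by parts, with $V\ge1$, gives
\begin{equation}\label{Psi}
\partial_t\Psi+M|\nabla\Psi|=M\int_0^{|v|}\vartheta(r-V-Mt)\,dr\le M\Psi.
\end{equation}
Define
\[
\fD_0=\iint\Psi f+\iint s+\frac12\|\nabla\delta U\|_{L^2}^2,\qquad\fD=\fD_0+\|\delta f\|_{L^2}^2.
\]
Then $\fD\ge D$ and $\fD(0)=D(0)$.

\textbf{Step 3)} \emph{The energy.} Set
\[
\mathcal C(g)=-\int_0^gh(y)\,dy,\qquad P(U)=\int_{\R^3}\int_0^Y\big(h(y)+U-\tfrac12|w|^2\big)_+dy\,dw.
\]
Then $P'=n$ on the range of $U^L$, and $\int s\,dw=\int(\mathcal C(g)+Hg)\,dw+P(U^L)$. Moreover $\int\nabla U\cdot\nabla U^L=\int U^L(\rho-\rho_e)$. The terms $\int U^L\rho_e$ cancel, and we get
\[
\fD_0=\mathcal E+\iint\mathcal C(g)-\iint(\Pi+U^L)f+\int\Big(\frac12|\nabla U^L|^2+P(U^L)\Big).
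\]
In particular $\fD$ is bounded on $[0,T]$. The first term does not exceed its initial value, and the second is conserved. The derivative of the last term is $\int\rho^L\partial_tU^L$.

The function $\Pi+U^L$ is an admissible test function for the ion equation, as in Lemma \ref{ident}. Since $\nabla\Pi=v-\nabla\Psi$,
\[
\frac d{dt}\iint(\Pi+U^L)f=\int\rho\,\partial_tU^L-\iint(\partial_t\Psi-\nabla U^L\cdot\nabla\Psi)f-\iint\nabla\delta U\cdot\nabla\Pi\,f.
\]
Write $f=f^L+\delta f$ in the last integral, and put $j^L=\int vf^Ldv=\int\nabla\Pi\,f^Ldv$. The part containing $\delta f$ is $O(D)$, because $\nabla\Pi$ has compact support. Using \eqref{Psi}, we arrive at
\begin{equation}\label{almost}
\fD_0(t)\le\fD_0(0)+\int_0^t\Big(C\fD-\int(\rho-\rho^L)\,\partial_tU^L+\int\nabla\delta U\cdot j^L\Big)dt'.
\end{equation}

We now use the three equations
\begin{gather*}
\partial_t\rho^L+\operatorname{div}j^L=\int q\,dv,\qquad\partial_t\rho^L=\big(-\Delta+n'(U^L)\big)\partial_tU^L,\\
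-\Delta\delta U=(\rho-\rho^L)-\big(\rho_e-n(U^L)\big).
\end{gather*}
Together with \eqref{defect}, they give
\[
\int\nabla\delta U\cdot j^L=\int(\rho-\rho^L)\,\partial_tU^L-\cL(\partial_tU^L)-\iint q\,\delta U.
\]
The last term is $O(D+L^{-3})$ by \eqref{res}. Inserting this in \eqref{almost} and adding \eqref{L2} proves \eqref{en}.
\end{proof}

It remains to construct solutions of the limit system. For a function $\phi$ of $(x,v)$, or of $x$ alone, let
\[
\|\phi\|_k=\sum_{|\alpha|+|\beta|\le k}\sup\jb{x}^{p+|\alpha|}|\partial_x^\alpha\partial_v^\beta\phi|.
\]

\begin{lemma}\label{exist}
Let $F$ satisfy Assumption 1, and let $T>0$. Suppose that $\barf(0)\ge0$ and $\mu$ vanish for $|v|\ge V-1$, and that $\|\barf(0)-\mu\|_6\le a$ with $a$ small enough. Then \eqref{limit} has a unique small solution on $[0,T]$. It satisfies Assumption 2 with $K\lesssim a$ and $M^*\lesssim1$.
\end{lemma}
\begin{proof}
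The function $n$ is smooth near $0$, and $n'(0)>0$. The kernel of $(n'(0)-\Delta)^{-1}$ and its gradient are integrable against every polynomial weight, and $\|\cdot\|_k$ is an algebra norm. By contraction, each $\varrho$ with $\|\varrho-1\|_6$ small determines a unique small solution of $-\Delta U+n(U)=\varrho$. The map $\varrho\mapsto(U,\nabla U)$ is Lipschitz in $\|\cdot\|_k$ for $k\le6$.

Given $U$, let $\phi$ solve
\[
(\partial_t+v\cdot\nabla_x-\nabla U\cdot\nabla_v)\phi=\nabla U\cdot\nabla_v\mu,\qquad\phi(0)=\barf(0)-\mu.
\]
If $\|\nabla U\|_6\le\min\{1,1/T\}$, then $\phi$ is supported in $|v|\le V$. Apply $\jb{x}^{p+|\alpha|}\partial_x^\alpha\partial_v^\beta$ to the equation. The commutator with $v\cdot\nabla_x$ exchanges a derivative in $v$ for one in $x$, which has better decay. The commutators with the force and with the weight are also bounded by $C\|\phi\|_6$. Thus
\[
\|\phi(t)\|_6\le e^{Ct}\Big(a+C\int_0^t\|\nabla U\|_6\,dt'\Big).
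\]
For a large $C'$ and small $a$, the Picard iterates therefore satisfy $\|\phi(t)\|_6\le2ae^{C't}$. The same estimate for differences, in the norm $\|\cdot\|_0$, gives convergence and uniqueness. The bounds on the first two time derivatives follow by differentiating the transport and elliptic equations. Each of them costs one derivative in $(x,v)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
All the data satisfy the hypotheses of Lemma \ref{exist}, with $Ca$ in place of $a$. In (1) we have $h_*\le K\lesssim a$, so (P) holds for small $a$.

In (2), uniqueness shows that $\bU$ is radial and that $\bU(0)=U_0$. Hence $\partial_r\bU(0)=apr\jb{r}^{-p-2}$. Since $\partial_r\bU$ vanishes at the origin, the bound $K\lesssim a$ on $[0,1]$ gives $|\partial_t\partial_r\bU|\lesssim ar\jb{r}^{-p-2}$. So (R) holds on an interval independent of $a$.

In (3), $\bU(0)=0$ and
\[
\partial_t\bU(0)=-a\Big(\int v_1^2\mu\,dv\Big)\big(n'(0)-\Delta\big)^{-1}\partial_1\varphi=:aU_1.
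\]
The function $U_1$ is nonzero and has zero integral, so it is positive on some ball. This gives the hypotheses of the lower bound in Theorem \ref{main}. Moreover $\bU(t)=atU_1+O(at^2)$. For a small $t_1$ independent of $a$, we get $\int\bU(t_1)_+^{7/2}dx\gtrsim a^{7/2}$. Since $m_0=0$, the hypotheses of Theorem \ref{maxw}(1) and (3) hold as well.
\end{proof}

\end{document}
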